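\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[left=1in,right=1in,top=1.1in,bottom=1.1in]{geometry}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\En{\mathcal{E}}
\def\F{\mathcal{F}}
\def\SU{\mathrm{SU}(2)}
\def\Ufin{\mathcal{U}_{\rm fin}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\tr{\operatorname{tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{obs}[thm]{Remark}

\begin{document}

\title{Compact targets for cocycles of Bernoulli shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary: 37A20; Secondary: 60G10, 46L10.}
\keywords{cocycle superrigidity, factors of i.i.d., extra randomness,
$\ell^2$-Betti numbers.}

\begin{abstract}
We show that cocycle superrigidity of Bernoulli shifts depends on the target,
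even among finitely presented groups with vanishing first $\ell^2$-Betti
number. For an explicit free-by-cyclic group, and for some hyperbolic groups,
all cocycles with countable target untwist while some cocycle with values in
$\SU$ does not. We also construct a finitely generated group with vanishing
first $\ell^2$-Betti number whose Bernoulli shifts have non-trivial
\emph{scalar} cohomology. Thus the scalar obstruction of Peterson and Sinclair
has no converse, and their question on $\Ufin$ targets has a negative answer.
The proofs add fresh randomness and condition on the old one.
\end{abstract}

\maketitle

\section{Introduction}

We start with an elementary question. Let $F$ be the free group on $u,v$, let
$L$ be a group, and let $(Z_g)_{g\in F}$ be an $L$-valued random field such
that:
\begin{itemize}
\item[a)] $Z$ is a factor of i.i.d., that is, a measurable function of an
i.i.d.\ family indexed by $F$ which commutes with left translations;
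\item[b)] almost surely,
\begin{equation}\label{eq}
Z_g\,Z_{gu}\,Z_{gv}=1\qquad\text{for every }g\in F.
\end{equation}
\end{itemize}
\begin{center}
{\it Must $Z$ be deterministic?}
\end{center}
There is one equation per unknown, and the linearized equation has no non-zero
solution in $\ell^2(F)$, so one expects a positive answer. We shall see that
the answer is positive for every countable $L$, and {\it negative} for $L=\SU$.

To explain why this matters, consider a \emph{Bernoulli action} of a countable
group $\Gamma$, namely the left shift on $X=X_0^\Gamma$, where $X_0$ is a
non-trivial standard probability space. Write
$\sigma_g\varphi(x)=\varphi(g^{-1}x)$. A \emph{cocycle} with target $L$ is a
family of measurable maps $w_g:X\to L$ with $w_{gh}=w_g\,\sigma_g(w_h)$ almost
everywhere. It \emph{untwists} if there is a measurable $\varphi:X\to L$ such
that $\varphi\,w_g\,\sigma_g(\varphi)^{-1}$ is constant for each $g$. The
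action is \emph{$L$-superrigid} if all such cocycles untwist. Here is our first
result.

\begin{thm}\label{main}
Let $K$ be a countable group which either has property $(T)$ or equals
$K_0\times\Z$ with $K_0$ non-amenable. Let $b,c\in K$ freely generate a
subgroup of infinite index, and put
\[
\Gamma=\langle K,u\mid u^2bu=c\rangle .
\]
Then $\Gamma$ is non-amenable and $\beta_1^{(2)}(\Gamma)=0$. Moreover, every
Bernoulli action of $\Gamma$
\begin{enumerate}
\item[\rm(i)] is $L$-superrigid for every countable group $L$;
\item[\rm(ii)] is not $L$-superrigid for any compact Lie group $L$ with
non-abelian identity component.
\end{enumerate}
In particular this holds for the free-by-cyclic group
$\langle b,u,t\mid [t,b]=[t,u^2bu]=1\rangle$.
\end{thm}

Let $\Ufin$ be the class of closed subgroups of unitary groups of separable
II$_1$ factors. It contains the countable groups and the compact Lie groups.
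Popa \cite{Popa07,Popa08} proved that the Bernoulli actions of an infinite
property $(T)$ group, or of the product of a non-amenable group with an
infinite group, are $L$-superrigid for all $L\in\Ufin$. The same conclusion
holds when the group von Neumann algebra is $L^2$-rigid \cite{PS}, and for
non-amenable inner amenable groups \cite{TD}. Bowen and Tucker-Drob \cite{BTD}
proved that a relative form of this property is invariant under measure
equivalence. All these results treat countable and compact targets alike.

In the other direction, Peterson and Sinclair \cite{PS} showed that
$\beta_1^{(2)}(\Gamma)>0$ already prevents superrigidity for the circle $\T$.
They asked whether $\beta_1^{(2)}(\Gamma)=0$ suffices for
$\Ufin$-superrigidity of non-amenable groups. The problem is restated in
\cite{BTD}, where a version of it is attributed to Popa. Theorem \ref{main}
answers it negatively, with examples that are nevertheless superrigid for all
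countable targets.

Our strategy resembles the work of Poly and Zheng \cite{PZ} on almost sure
convergence on chaoses, whose exchangeable pair we use for countable
targets. They adjoin an independent noise and condition on the
original one. What remains is a polynomial of low degree in the new noise, so
its components can be separated and its moments compared. We use a similar device to
\emph{construct} a random field. Given an approximate solution $Z$ of
\eqref{eq}, we replace $Z_g$ by $e^{\xi_g}Z_g$, where $\xi$ is conditionally
Gaussian and built from a fresh noise. Conditioning on $Z$ removes the odd
terms in the expansion of the error, and the quartic term is controlled by the
variance. Only the quadratic term matters, and we choose the covariance of
$\xi$ to make it negative. If the mean square error is of order $\En$, it
decreases by about $\En^{2/3}$ per unit of variance spent. Since
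$\int_0^1\En^{-2/3}d\En<\infty$, the total variance is finite and the iterates
converge almost surely.

\medskip

\noindent{\bf Notation.} We identify $\SU$ with the unit quaternions and $\R^3$
with the span of $\mathbf i,\mathbf j,\mathbf k$. For $Z\in\SU^F$ we write
$\Pi_g=Z_gZ_{gu}Z_{gv}$. If $Z$ is random and stationary under left
translations, its \emph{energy} is
\[
\En(Z)=\E[1-\Re\Pi_1]=\tfrac12\E|\Pi_1-1|^2\in[0,2].
\]

The strategy above gives the following statement, from which Theorem
\ref{main}(ii) is derived.

\begin{thm}\label{correct}
Let $Z$ be a stationary $\SU$-valued field on $F$. There is a solution
$Z^\infty$ of \eqref{eq}, which is an equivariant measurable function of $Z$
and of an independent i.i.d.\ field, such that
\[
\E|Z^\infty_1-Z_1|\le C\,\En(Z)^{1/6}.
\]
Here $C$ is an absolute constant.
\end{thm}

Non-commutativity is essential in this construction. In our last result we
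reach scalar cocycles by another use of extra randomness, at the price of
infinitely many relations.

\begin{thm}[\bf Scalar case]\label{scalar}
There is a finitely generated non-amenable group $\Gamma$ with
$\beta^{(2)}_1(\Gamma)=0$ none of whose Bernoulli actions is $\T$-superrigid.
They are not $L$-superrigid for any compact Lie group $L$ of positive
dimension.
\end{thm}

\begin{obs}{\rm Several ingredients come from elsewhere. Amalgamating a free
group with a direct product is the device of \cite{OAI}, where it is used to
study cost. Descent along negative directions of a Hessian was used by
Montanari and Subag \cite{MS} to solve random polynomial systems in finite
dimension. Our starting field is a truncated Gaussian wave, as in \cite{CGHV}.
Inequality \eqref{ent} is one of the known entropy inequalities for factors of
i.i.d.\ \cite{Bowen,BGH}. Relations of large finite order were used to lower
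$\beta_1^{(2)}$ by small amounts in \cite{LO}. Finally, as we recall it, the
principle that a long word can be steered by a small change of its letters
appears in OpenAI's 2026 work on free group factors.}
\end{obs}

We do not settle the following two questions.

\medskip

\noindent{\bf Open question 1.} Can the group in Theorem \ref{scalar} be
finitely presented?

\medskip

\noindent{\bf Open question 2.} Are the Bernoulli actions of closed hyperbolic
$3$-manifold groups $\SU$-superrigid?

\medskip

Section \ref{sec-su2} contains the proof of Theorem \ref{correct}. In Section
\ref{sec-coc} we pass to cocycles and prove Theorems \ref{main} and
\ref{scalar}, in two separate subsections.

\section{Exact solutions with values in $\SU$}\label{sec-su2}

Take two copies of $F$, whose elements we call \emph{sites} and \emph{cells}.
Join the cell $g$ to the sites $g_1=g$, $g_2=gu$ and $g_3=gv$. The resulting
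graph is a $3$-regular tree, because contracting the edges from each cell $g$
to the site $g$ gives the Cayley tree of $F$.

Fix $Z\in\SU^F$. For $\xi:F\to\R^3$ and a cell $g$, set
\[
\eta_1=\xi_{g_1},\qquad \eta_2=Z_{g_1}\xi_{g_2}Z_{g_1}^{-1},\qquad
\eta_3=(Z_{g_1}Z_{g_2})\,\xi_{g_3}\,(Z_{g_1}Z_{g_2})^{-1}.
\]
Replacing each $Z_h$ by $e^{\xi_h}Z_h$ turns $\Pi_g$ into
$\Pi_g'=e^{\eta_1}e^{\eta_2}e^{\eta_3}\Pi_g$. Recall that
$\eta\eta'=-\langle\eta,\eta'\rangle+\eta\times\eta'$ on $\R^3$. The fourth
derivative of $s\mapsto e^{s\eta_1}e^{s\eta_2}e^{s\eta_3}$ is bounded by
$(\sum_i|\eta_i|)^4\le27\sum_i|\eta_i|^4$. Hence Taylor's formula gives
\begin{equation}\label{taylor}
1-\Re\Pi'_g\le 1-\Re\Pi_g+o_g(\xi)+q_g(\xi)+\frac98\sum_{i=1}^3|\xi_{g_i}|^4,
\end{equation}
where $o_g$ is an odd polynomial of degree at most three, and
\[
q_g(\xi)=\frac12\Re\Pi_g\,|\eta_1+\eta_2+\eta_3|^2
+\Big\langle\Im\Pi_g,\sum_{i<j}\eta_i\times\eta_j\Big\rangle .
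\]
Since $|q_g(\xi)|\le\frac52\sum_i|\xi_{g_i}|^2$, the formula
$\langle A\xi,\xi\rangle=\sum_gq_g(\xi)$ defines a self-adjoint operator $A$ on
$\ell^2(F;\R^3)$ with $\|A\|\le8$. This operator and its spectral projections
are equivariant Borel functions of $Z$. We denote by $P_{hh'}$ the $3\times3$
blocks of an operator $P$.

The main point is that $A$ has enough negative spectrum.

\begin{lemma}\label{spec}
For each $\delta>0$ there is $p(\delta)>0$ with the following property. Let $Z$
be stationary with energy $\En\ge\delta$, let $\lambda=\En^{2/3}/144$, and let
$P$ be the spectral projection of $A$ on $(-\infty,-\lambda]$. Then
$\E\tr P_{11}\ge p(\delta)$.
\end{lemma}

\begin{proof}
We shall construct a random vector $\xi$, supported in a deterministic finite
set $\Sigma$, such that
\begin{equation}\label{goal}
\E\big[\langle A\xi,\xi\rangle+\lambda\|\xi\|^2\big]\le-\kappa<0 ,
\end{equation}
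with $|\Sigma|$, $\sup\|\xi\|$ and $1/\kappa$ bounded in terms of $\delta$.
This suffices, because $A+\lambda\ge-8P$ and
$\|P\xi\|^2\le\|\xi\|^2\sum_{h\in\Sigma}\tr P_{hh}$. Note that
$\lambda\le1/64$.

\medskip

\noindent{\bf Step 1: removing the rotations.} Each edge of the tree carries
the rotation that maps $\xi_{g_i}$ to $\eta_i$. As there is no cycle, we can
choose rotations $O_h$ at the sites and $O'_g$ at the cells, measurably in $Z$,
so that the substitution $\xi_h=O_h\tilde\xi_h$ gives
$\eta_i=O_g'\tilde\xi_{g_i}$ at every cell $g$. Put $e_g=(O_g')^{-1}\Im\Pi_g$
and $(D\tilde\xi)_g=\sum_i\tilde\xi_{g_i}$. Then
\begin{equation}\label{flat}
q_g(\xi)=\frac12\Re\Pi_g\,|(D\tilde\xi)_g|^2
+\Big\langle e_g,\sum_{i<j}\tilde\xi_{g_i}\times\tilde\xi_{g_j}\Big\rangle .
\end{equation}
The field $e$ need not be stationary, but $\E|e_g|^2=\E|\Im\Pi_1|^2$ for all
$g$.

\medskip

\noindent{\bf Step 2: waves.} Consider the branch of the tree that starts at
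the site $1$ and avoids the cell $1$. The site $1$ forms generation $0$. Each
site of generation $k$ has two child cells, also said to be of generation $k$,
and each of these has two child sites, of generation $k+1$. So generation $k$
has $4^k$ sites and $2\cdot4^k$ cells.

Given a finitely supported sequence $(\chi_k)_{k\ge0}$, let
$\alpha_h=(-1/2)^k\chi_k$ on the sites of generation $k$, and $\alpha_h=0$ off
the branch. Then $D\alpha$ equals $\chi_0$ at the cell $1$, equals
$(-1/2)^k(\chi_k-\chi_{k+1})$ at the cells of generation $k$, and vanishes
elsewhere. Therefore
\begin{equation}\label{wave}
\|\alpha\|^2=\sum_k\chi_k^2,\qquad
\|D\alpha\|^2=\chi_0^2+2\sum_k(\chi_k-\chi_{k+1})^2 .
\end{equation}

We have $1-\Re\Pi_1\le2|\Im\Pi_1|^2$ whenever $\Re\Pi_1\ge-1/2$. It follows
that $\P(\Re\Pi_1<-1/2)\ge\En/4$ or $\E|\Im\Pi_1|^2\ge\En/4$.

In the first case take $\chi_k=(1-k/8)_+$. Let $\tilde\xi=\alpha\mathbf i$ on
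the event $\{\Re\Pi_1<-1/2\}$, and $\tilde\xi=0$ otherwise. The cross products
in \eqref{flat} vanish. On this event,
$\langle A\xi,\xi\rangle\le-\frac14+\frac18$ and $\|\xi\|^2\le4$. Thus
\eqref{goal} holds with $\kappa=\En/64$.

\medskip

\noindent{\bf Step 3: the second case.} Now assume $\E|\Im\Pi_1|^2\ge\En/4$.
Let $R=\lceil\lambda^{-1/2}\rceil$ and
\begin{equation}\label{trap}
\chi_k=\min\big\{k/R,\ 1,\ (3-k/R)_+\big\},\qquad\text{so that}\quad
R\le\|\alpha\|^2\le3R,\quad\|D\alpha\|^2=4/R .
\end{equation}
Let $\mathcal C$ be the set of cells of generations $R,\dots,2R-1$. Give a cell
$g\in\mathcal C$ of generation $k$ the weight $m_g=4^{-k}/2$, so that
$\sum_{\mathcal C}m_g=R$. If $h',h''$ are the children of $g$, define $\beta^g$
to be $\alpha$ on $h'$ and its descendants, $-\alpha$ on $h''$ and its
descendants, and zero elsewhere.

The vectors $\beta^g$ are pairwise orthogonal. Indeed, if $g'$ is a descendant
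of $g$, then exchanging the two branches below $g'$ preserves $\beta^g$ and
changes the sign of $\beta^{g'}$. If neither cell descends from the other, the
supports are disjoint. We have $(D\beta^g)_g=0$, and the same argument shows
that the vectors $D\beta^g$ are pairwise orthogonal. The descendants of $g$
make up a proportion $m_g$ of each later generation, whence
\[
\|\beta^g\|^2\le3R\,m_g,\qquad\|D\beta^g\|^2\le4m_g/R .
\]

Next, set
$\omega_g(\alpha,\beta)=\sum_{i<j}(\alpha_{g_i}\beta_{g_j}-\alpha_{g_j}\beta_{g_i})$.
On the sites of any cell $g'\ne g$, the vector $\beta^g$ is a multiple of
$\alpha$, so $\omega_{g'}(\alpha,\beta^g)=0$. On the parent and the two
children of $g$, the vectors $\alpha$ and $\beta^g$ are $(-1/2)^{k+1}$ times
$(-2,1,1)$ and $(0,1,-1)$. Inspection of the three possible positions of the
parent gives $|\omega_g(\alpha,\beta^g)|=2\cdot4^{-k-1}=m_g$. We label
$h',h''$ so that $\omega_g(\alpha,\beta^g)=m_g$.

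Since $\sum_{\mathcal C}m_g\E|e_g|^2\ge R\En/4$, one coordinate axis carries at
least a third of this sum. After a cyclic permutation of the axes, we may
assume that
\[
a_g=\langle e_g,\mathbf k\rangle\quad\text{and}\quad
V=\sum_{g\in\mathcal C}m_ga_g^2\quad\text{satisfy}\quad \E V\ge R\En/12 .
\]
Put $\beta=\sum_{\mathcal C}a_g\beta^g$, $\theta=(\E V)^{-1/2}$ and
$\tilde\xi=\alpha\mathbf i-\theta\beta\mathbf j$. The sum of cross products at
a cell $g$ is $-\theta\omega_g(\alpha,\beta)\mathbf k$. By \eqref{flat} and the
preceding facts,
\[
\langle A\xi,\xi\rangle+\lambda\|\xi\|^2
\le\Big(\frac2R+3\lambda R\Big)(1+\theta^2V)-\theta V .
\]
As $\lambda^{-1/2}\le R\le\frac98\lambda^{-1/2}$ and
$\En=12^3\lambda^{3/2}$, the expectation of the right-hand side is at most
\[
\frac4R+6\lambda R-\sqrt{R\En/12}\le11\sqrt\lambda-12\sqrt\lambda .
\]
This is \eqref{goal} with $\kappa=\sqrt\lambda$. Finally, $\xi$ is supported in
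the first $3R$ generations, and $\|\xi\|^2\le3R(1+12/\En)$ because $V\le R$.
\end{proof}

We can now carry out the conditioning argument.

\begin{proof}[Proof of Theorem \ref{correct}]
We first describe one step. Let $\En=\En(Z)>0$, and let $\lambda$ and $P$ be as
in Lemma \ref{spec}. Take i.i.d.\ standard Gaussian vectors $(W_h)_{h\in F}$ in
$\R^3$, independent of $Z$, and put
\[
t=\frac\lambda{62},\qquad \xi_h=\sqrt t\sum_{h'\in F}P_{hh'}W_{h'},\qquad
Z'_h=e^{\xi_h}Z_h .
\]
The field $Z'$ is an equivariant function of $(Z,W)$. Given $Z$, the field
$\xi$ is centered Gaussian with covariance $tP$. Write
$s=\E|\xi_1|^2=t\,\E\tr P_{11}$.

Condition \eqref{taylor} on $Z$. The odd term disappears. Since
$\tr P_{11}\le3$, the Gaussian moment bound gives
\[
\E|\xi_1|^4\le3t^2\,\E(\tr P_{11})^2\le9ts .
\]
To compute the quadratic term, let $\delta_{h,l}$ ($h\in F$, $l\le3$) be the
standard basis of $\ell^2(F;\R^3)$. By stationarity,
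\begin{align*}
\E\,q_1(\xi)&=t\sum_{h,l}\E\,q_1(P\delta_{h,l})
=t\sum_{h,l}\E\,q_{h^{-1}}(P\delta_{1,l})\\
&=t\sum_l\E\langle AP\delta_{1,l},P\delta_{1,l}\rangle\le-\lambda s ,
\end{align*}
all the sums being absolutely convergent. Hence $\En'=\En(Z')$ satisfies
\begin{equation}\label{drop}
\En'\le\En-\lambda s+31ts=\En-\lambda s/2 .
\end{equation}
By the concavity of the cube root,
\begin{equation}\label{cost}
s\le288\,\En^{-2/3}(\En-\En')\le864\big(\En^{1/3}-\En'^{\,1/3}\big).
\end{equation}

Starting from $Z^0=Z$, iterate this step with a fresh noise each time, and do
nothing once the energy is zero. We obtain fields $Z^n$, increments $\xi^n$ and
variances $s_n$. By \eqref{drop} and Lemma \ref{spec}, each step taken from an
energy at least $\delta$ lowers it by an amount bounded below in terms of
$\delta$. Thus $\En(Z^n)\to0$. By \eqref{cost},
\[
\sum_ns_n\le864\,\En(Z)^{1/3}.
\]

Let $\F_n$ be generated by $Z$ and the first $n$ noises. We have
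$|Z_1^{n+1}-Z_1^n|\le|\xi^n_1|$. The conditional symmetry of $\xi^n$ gives
\[
\E[Z^{n+1}_1-Z^n_1\mid\F_n]=\big(\E[\cos|\xi^n_1|\mid\F_n]-1\big)Z^n_1,
\]
whose $L^1$-norm is at most $s_n/2$. So $Z_1^n-Z_1$ is the sum of a martingale
with squared $L^2$-norm at most $\sum s_n$ and of a process with expected total
variation at most $\frac12\sum s_n$. It converges almost surely, and by
stationarity so does every $Z^n_h$. The limit $Z^\infty$ has zero energy by
bounded convergence, and
\[
\E|Z_1^\infty-Z_1|\le\Big(\sum s_n\Big)^{1/2}+\frac12\sum s_n
\le C\,\En(Z)^{1/6}.\qedhere
\]
\end{proof}

This answers the opening question for $\SU$.

\begin{lemma}\label{exist}
There is an $\SU$-valued factor of i.i.d.\ solution $Z$ of \eqref{eq} such that
$Z_1$ is not almost surely contained in any set $\{\gamma,-\gamma\}$.
\end{lemma}

\begin{proof}
Let $\alpha$ be the wave given by \eqref{trap}, with $R$ an arbitrary positive
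integer. For i.i.d.\ real standard Gaussians $(W_g)$, put
$\zeta_h=\|\alpha\|^{-1}\sum_g\alpha_{g^{-1}h}W_g$. Each $\zeta_h$ is standard
Gaussian, while $\zeta_1+\zeta_u+\zeta_v$ has variance
$\|D\alpha\|^2/\|\alpha\|^2\le4/R^2$. So the field $(e^{\mathbf i\zeta_h})$ has
energy at most $2/R^2$. Theorem \ref{correct} provides a factor of i.i.d.\
solution with $\E|Z_1-e^{\mathbf i\zeta_1}|\le C'R^{-1/3}$. The law of
$e^{\mathbf i\zeta_1}$ has no atoms and does not depend on $R$, so any large
$R$ will do.
\end{proof}

\section{Cocycles of Bernoulli shifts}\label{sec-coc}

Both groups that we study are amalgamated free products, so we begin with what
they have in common. Recall that a non-amenable group $\Gamma$ has
$\beta_1^{(2)}(\Gamma)=0$ if and only if $H^1(\Gamma,\ell^2\Gamma)=0$
\cite[Corollary 2.4]{PT}.

\begin{lemma}\label{amalg}
Let $\Gamma=B*_JK$ with $J$ of infinite index in $K$, and let $X$ be a
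Bernoulli action of $\Gamma$.
\begin{enumerate}
\item[\rm(i)] The action of $B$ on $X$ is isomorphic to its Bernoulli action
with any prescribed atomless base.
\item[\rm(ii)] Let $L$ be a compact Lie group. An $L$-valued cocycle $w$ of $B$
which equals $1$ on $J$ extends to a cocycle of $\Gamma$ which equals $1$ on
$K$. If the extension untwists, then every $w_g$ is constant.
\item[\rm(iii)] If $K$ has property $(T)$, or $K=K_0\times\Z$ with $K_0$
non-amenable, then every additive cocycle $\beta:\Gamma\to\ell^2\Gamma$ is
cohomologous to one that vanishes on $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $B\cap K=J$, the index of $B$ is infinite. The restricted action is
Bernoulli with base $X_0^{B\backslash\Gamma}$, which is atomless.

(ii) A cocycle is the same thing as a homomorphism $g\mapsto(w_g,g)$ into
$L^0(X,L)\rtimes\Gamma$, so the extension exists by the universal property.
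Suppose that $\varphi w_g\sigma_g(\varphi)^{-1}=\rho(g)$ is constant for each
$g$. Then $\varphi=\rho(k)\sigma_k(\varphi)$ for $k\in K$. For a bi-invariant
metric $d$ on $L$, the function $d(\varphi(x),\varphi(x'))$ on $X\times X$ is
therefore $K$-invariant, hence constant by mixing. It takes arbitrarily small
values with positive probability, so it vanishes. Thus $\varphi$ is constant,
and so is $w_g$.

(iii) For property $(T)$ this is the Delorme--Guichardet theorem. In the other
case, let $t$ generate $\Z$. For $k\in K_0$ we have
$(1-k)\beta(t^n)=(1-t^n)\beta(k)$. As $K_0$ is non-amenable, its representation
on $\ell^2\Gamma$ has spectral gap, so $\sup_n\|\beta(t^n)\|<\infty$. After
subtracting a coboundary, $\beta(t)=0$. Then each $\beta(k)$ is a $t$-invariant
vector of $\ell^2\Gamma$, hence zero.
\end{proof}

\subsection{Countable versus compact targets}

For the countable case we need an entropy inequality. Write $\mathsf H$ for
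Shannon entropy.

\begin{lemma}\label{stop}
There is $p_0>0$ with the following property. Let $(I_g)_{g\in F}$ be a
$\{0,1\}$-valued factor of i.i.d.\ such that $I_1+I_u+I_v\ne1$ almost surely.
Then $\E I_1=0$ or $\E I_1\ge p_0$.
\end{lemma}

\begin{proof}
Put $Y_g=(I_g,I_{gu},I_{gv})$. We claim that every $\{0,1\}$-valued factor of
i.i.d.\ satisfies
\begin{equation}\label{ent}
\mathsf H(Y_1)\ge2\,\mathsf H(I_1).
\end{equation}
By approximation in probability, it suffices to treat factors of a Bernoulli
shift with finite base. Bowen \cite[Section 1.2]{Bowen} proved that such a
factor, having a finite generating partition, has non-negative $f$-invariant.
Computing this invariant from the generating observable $Y_1$ gives
\[
0\le f\le\mathsf H(Y_1,Y_u)+\mathsf H(Y_1,Y_v)-3\,\mathsf H(Y_1).
\]
Both $Y_1$ and $Y_u$ determine $I_u$, so
$\mathsf H(Y_1,Y_u)\le2\mathsf H(Y_1)-\mathsf H(I_1)$. The same holds for $v$,
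and \eqref{ent} follows.

Let $p=\E I_1$. Our assumption gives $\P(Y_1\ne0)\le3p/2$. As $p\to0$, we get
$\mathsf H(Y_1)\le(\frac32+o(1))\,p\log(1/p)$, while
$\mathsf H(I_1)\sim p\log(1/p)$. This contradicts \eqref{ent} for small $p>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F$ be the free group on $u,b$. With $v=u^2b$, it is also free on $u,v$.
The elements $b$ and $u^2bu$ of $F$ do not commute, so they freely generate a
subgroup $J$, and $\Gamma=F*_JK$. In particular $\Gamma$ is non-amenable.

If $\beta:\Gamma\to\ell^2\Gamma$ is an additive cocycle vanishing on $K$, then
$0=\beta(u^2bu)=(1+u+v)\beta(u)$. Non-zero elements of $\mathbb CF$ act
injectively on $\ell^2F$ \cite{Linnell}, hence on $\ell^2\Gamma$. So $\beta=0$,
and Lemma \ref{amalg}(iii) gives $\beta_1^{(2)}(\Gamma)=0$.

\medskip

\noindent{\bf Compact targets.} By Lemmas \ref{amalg}(i) and \ref{exist}, there
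is $z:X\to\SU$ such that $Z_g=\sigma_g(z)$ solves \eqref{eq} and $z$ is not
constant modulo $\pm1$. Define a cocycle of $F$ by $w_u=z$ and $w_b=1$. Then
$w_{u^2bu}=Z_1Z_uZ_v=1$, so $w$ equals $1$ on $J$. A compact Lie group $L$ with
non-abelian identity component receives a continuous homomorphism $\iota$ from
$\SU$ with kernel in $\{\pm1\}$. As $\iota\circ z$ is not constant, Lemma
\ref{amalg}(ii) extends $\iota\circ w$ to a cocycle of $\Gamma$ that does not
untwist.

\medskip

\noindent{\bf Countable targets.} Let $w$ be a cocycle of $\Gamma$ with
countable target $L$. The action of $K$ on $X$ is Bernoulli. By Popa's theorem
quoted in the introduction, we may therefore assume that $w_k=\rho(k)$ is
constant for $k\in K$. With $z=w_u$ and $Z_g=\sigma_g(z)$, the defining
relation reads
\[
Z_gZ_{gu}\,\rho(b)\,Z_{gv}=\rho(c)\qquad(g\in F).
\]
Any two of the three variables determine the third.

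We now use the exchangeable pair of \cite[Section 3.1]{PZ}. Let $x^t$ be
obtained from $x\in X$ by resampling each coordinate independently with
probability $1-e^{-t}$. Let $I_g$ be the indicator of $Z_g(x)\ne Z_g(x^t)$.
This field satisfies the assumptions of Lemma \ref{stop}. Approximating $z$ by
functions of finitely many coordinates shows that $\E I_1\to0$ as $t\to0$.
Hence $z(x^t)=z(x)$ almost surely for some $t>0$.

For $\gamma\in L$, the indicator $\psi$ of $\{z=\gamma\}$ thus satisfies
$\E[\psi(x^t)\mid x]=\psi(x)$. This conditional expectation multiplies the
Hoeffding component of order $k$ by $e^{-kt}$, so $\psi$ is constant. Therefore
$w_u$ is constant. Since $K$ and $u$ generate $\Gamma$, all the $w_g$ are
constant. The last two paragraphs also answer the opening question for
countable $L$.

\medskip

\noindent{\bf The example.} The group displayed in the theorem corresponds to
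$K=\langle b,c\rangle\times\langle t\rangle$. Put $y_i=t^{i-1}ut^{-i}$, so that
$u^2bu=y_1y_2by_3t^3$. The relations say that conjugation by $t$ acts by
\[
b\mapsto b,\qquad y_1\mapsto y_2,\qquad y_2\mapsto y_3,\qquad
y_3\mapsto(y_2by_3)^{-1}y_1(y_2by_3).
\]
This is an automorphism of the free group on $b,y_1,y_2,y_3$, so
$\Gamma\cong F_4\rtimes\Z$.
\end{proof}

\begin{obs}{\rm Let $K$ be an infinite torsion-free hyperbolic group with
property $(T)$. It contains a malnormal quasiconvex free subgroup of rank two
\cite{Kap}, necessarily of infinite index. With this choice of
$\langle b,c\rangle$, the group $\Gamma=F*_JK$ is hyperbolic by the combination
theorem \cite{BF,KM}. Note also that, by \cite{PS}, none of the groups in
Theorem \ref{main} has an $L^2$-rigid von Neumann algebra.}
\end{obs}

\subsection{The scalar case}

We shall impose infinitely many linear equations on a single real field. Their
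dimensions add up to $1$, so they have no common non-zero $\ell^2$ solution.
Their coefficients are so large, however, that each can be solved modulo $1$ by
a tiny correction.

For a group $B$, let $\mathcal A(B)$ be the norm closure of $\R B$ acting on
$\ell^2B$ on the left, and let $\tau$ be the canonical trace. We construct
groups $B_n$, elements $N_n\in\Z B_n$ and orthogonal projections
$P_n\in\mathcal A(B_n)$, starting from $B_0=\langle a\rangle\cong\Z$ and
$P_0=1$.

Suppose that $P=P_{n-1}$ is given, with $d=\tau(P)>0$. Let
$q=\lceil8/d\rceil$, take an integer $\ell\ge8\cdot10^4\cdot4^n/d$, and set
\[
B_n=B_{n-1}*\langle p_1,\dots,p_\ell\rangle*\langle y\mid y^q\rangle,\qquad
S=\sum_{i=1}^\ell p_i,\qquad e=\frac1q\sum_{j=0}^{q-1}y^j,\qquad N_n=q\,eS .
\]
Here the $p_i$ are free generators, and we omit the index $n$ on
$q,\ell,p_i,y,S,e$.

\begin{lemma}\label{gap}
The operator $M=eSP$ satisfies $MM^*\ge(d\ell/8)\,e$.
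\end{lemma}

\begin{proof}
We use the standard splitting of a free generator into creation and
annihilation parts. Let $E_i$ be the projection onto the span of the reduced
words beginning with the letter $p_i$, and let $C_i=p_i^{-1}(1-E_i)$. The range
of $C_i$ is spanned by words beginning with $p_i^{-1}$. Hence $C_i^*gC_j=0$ for
$g\in B_{n-1}\setminus\{1\}$, and $C_i^*C_j=\delta_{ij}(1-E_i)$. It follows
that $C_i^*PC_j=d\,\delta_{ij}(1-E_i)$. For every $\xi$, therefore,
\[
\Big\|P\sum_iC_i\xi\Big\|^2=d\sum_i\|(1-E_i)\xi\|^2\ge d(\ell-1)\|\xi\|^2
\ge\frac{d\ell}2\|\xi\|^2 .
\]
Now let $\xi=e\xi$, and put $E=\sum_iE_i$. The $q$ translates of the range of
$E$ by the powers of $y$ are orthogonal, so $\|E\xi\|^2\le\|\xi\|^2/q$. Thus
\[
\Big\|\sum_ip_i^{-1}E_i\xi\Big\|\le\sqrt\ell\,\|E\xi\|\le\sqrt{d\ell/8}\,\|\xi\|.
\]
As $M^*\xi=P\sum_i(C_i+p_i^{-1}E_i)\xi$, the triangle inequality gives
$\|M^*\xi\|\ge\sqrt{d\ell/8}\,\|\xi\|$.
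\end{proof}

So $MM^*$ is invertible in the corner $e\mathcal A(B_n)e$. Define
\[
T_n=M^*(MM^*)^{-1},\qquad P_n=P_{n-1}-T_nM .
\]
Then $P_n$ is the projection onto the vectors in the range of $P_{n-1}$ that
are killed by $N_n$. By induction it projects onto the common kernel of
$N_1,\dots,N_n$. Since $T_n=P_{n-1}T_n$ and $MT_n=e$, we have
\begin{equation}\label{T}
N_nT_n=q\,e,\qquad N_mT_n=0\quad(m<n),\qquad\|T_n\|\le2^{-n}/100 .
\end{equation}
Moreover $\tau(P_n)=d-1/q\in[7d/8,\,8d/9]$. So the construction can be
continued, and $\tau(P_n)\to0$.

\begin{proof}[Proof of Theorem \ref{scalar}]
At each stage $n$, write $p_{\ell+1}=y$ and define $k_0,\dots,k_\ell\in B_n$ by
\begin{equation}\label{k}
p_1=k_0,\qquad p_{i+1}=p_i\,a\,k_i\quad(1\le i\le\ell).
\end{equation}
Let $B=\bigcup_nB_n$, and let $J$ be the subgroup generated by the elements
$k_i$ of all stages. By the Higman--Neumann--Neumann embedding theorem, $J$
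lies in a finitely generated non-amenable group $K_0$. Put $K=K_0\times\Z$ and
$\Gamma=B*_JK$. By \eqref{k}, the group $\Gamma$ is generated by $K$ and $a$.
It is thus finitely generated and non-amenable.

\medskip

\noindent{\bf The Betti number.} Let $\beta:\Gamma\to\ell^2\Gamma$ be an
additive cocycle vanishing on $K$, and let $\xi=\beta(a)$. At stage $n$,
\eqref{k} gives $\beta(y)=S\xi$, so $0=\beta(y^q)=N_n\xi$. The space
$\ell^2\Gamma$ is a multiple of $\ell^2B_n$, hence $\xi=P_n\xi$ for every $n$.
But $\|P_n\delta_g\|^2=\tau(P_n)\to0$ for all $g\in\Gamma$, so $P_n\to0$
strongly and $\xi=0$. By Lemma \ref{amalg}(iii), $\beta_1^{(2)}(\Gamma)=0$.

\medskip

\noindent{\bf The cocycle.} By Lemma \ref{amalg}(i), we may assume that the
action of $B$ on $X$ is generated by independent uniform variables
$\sigma_g(U^n)$ on $[0,1]$, with $g\in B$ and $n\ge0$. Let $\F_n$ be generated
by those with upper index at most $n$. The representation $\sigma$ of $B$ on
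the real centered square-integrable functions is contained in a multiple of the
regular representation. It therefore extends to a contractive representation of
$\mathcal A(B)$, which preserves $\F_n$-measurability.

Let $z_0=\pm1/4$ be a fair sign depending on $U^0$. Suppose that $z_{n-1}$ is
centered, square-integrable and $\F_{n-1}$-measurable, and that
$\sigma(N_m)z_{n-1}$ is integer-valued for $m<n$. The function
$s=\sigma(N_n)z_{n-1}$ is $y$-invariant. So is the fractional part $U$ of
$\sum_{j<q}\sigma_{y^j}(U^n)$, which is uniform and independent of $\F_{n-1}$.
We round $s$ with this extra randomness:
\[
r=\lfloor s+U\rfloor-s,\qquad z_n=z_{n-1}+q^{-1}\sigma(T_n)r .
\]
This is well defined, because $|r|\le1$ and $\E[r\mid\F_{n-1}]=0$. Also
$\sigma(e)r=r$. By \eqref{T},
\[
\sigma(N_n)z_n=\lfloor s+U\rfloor,\qquad
\sigma(N_m)z_n=\sigma(N_m)z_{n-1}\quad(m<n),\qquad
\|z_n-z_{n-1}\|_2\le2^{-n}/100 .
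\]
Consequently $z_n$ converges in $L^2$ to some $z$ with $\|z-z_0\|_2\le1/100$,
and every $\sigma(N_m)z$ is integer-valued. The function $e^{2\pi\mathbf iz}$
is within $2\pi/100$ in $L^2$ of the fair sign $\pm\mathbf i$, so it is not
constant.

Define a $\T$-valued cocycle on the generators of $B$ by
$w_a=e^{2\pi\mathbf iz}$ and, at each stage,
\[
w_{p_i}=\exp\Big(2\pi\mathbf i\sum_{j<i}\sigma_{p_j}(z)\Big),
\qquad1\le i\le\ell+1 .
\]
The only relations of $B$ are $y^q=1$, one per stage. They are respected, since
$\prod_{j<q}\sigma_{y^j}(w_y)=\exp(2\pi\mathbf i\,\sigma(N_n)z)=1$. By
\eqref{k}, $w_{k_i}=1$ for all $i$, so $w$ equals $1$ on $J$. Lemma
\ref{amalg}(ii) extends $w$ to a cocycle of $\Gamma$ that does not untwist. The
same lemma applies after embedding $\T$ in any compact Lie group of positive
dimension.
\end{proof}

\end{document}
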